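\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{ithm}{Theorem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\inv}{inv}
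\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Solvable points on genus one curves over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Genus one curves, solvable points, Selmer groups, dihedral extensions.}
\subjclass[2020]{11G05, 11G40, 14G05}

\begin{abstract}
We prove that every genus one curve over a global function field has a solvable point, provided that a purely inseparable extension is allowed when the characteristic divides the period. Assuming the finiteness of Tate--Shafarevich groups, we also prove that solvable points exist over every number field with a real place, and over every number field when the $j$-invariant is not integral. The proofs use a dihedral twist of the Jacobian whose Selmer group is a prescribed line.
\end{abstract}

\maketitle

\section*{Introduction}

M.~\c{C}iperiani and A.~Wiles prove in~\cite{cw} that a genus one curve over $\QQ$ has a point over a solvable extension if it has points everywhere locally and its Jacobian is semistable. Whether every genus one curve over a global field has a solvable point is an open problem. Curves of genus $0$, $2$, $3$ and $4$ have solvable points for geometric reasons, and over suitable fields there are curves of large genus which have none~\cite{pal}. A genus one curve has no canonical divisor of positive degree to start from, and its index can be arbitrarily large. In this paper we solve the problem over global function fields, up to inseparability. Over most number fields we reduce it to the finiteness of Tate--Shafarevich groups.

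We begin with some terminology. A finite extension of fields is \emph{solvable} if it is separable and its Galois closure has solvable Galois group. Towers and composites of solvable extensions are solvable. A \emph{genus one curve} $C/k$ is smooth, projective and geometrically connected. If $E$ is its Jacobian, the \emph{period} of $C$ is the order of its class in $H^1(k,E)$.

\begin{ithm}[\textbf{A}]
Let $k$ be a global function field and let $C/k$ be a genus one curve. If the period of $C$ is prime to the characteristic, then $C$ has a point over a solvable extension of $k$. In general, $C$ has a point over a finite purely inseparable extension of a solvable extension of $k$.
\end{ithm}

Theorem~(\textbf{A}) is unconditional, and assumes nothing about the reduction or the local points of $C$. For an elliptic curve $E$ over a number field $k$ we consider the following hypothesis.
\begin{itemize}
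\item[\textbf{H}] Either $k$ has a real place, or there are a prime number $r$ and a finite place $v\nmid r$ such that the action of $G_{k_v}$ on the Tate module $T_rE$ is not abelian.
\end{itemize}
The second alternative holds whenever $j(E)$ is not an algebraic integer.

\begin{ithm}[\textbf{B}]
Let $C$ be a genus one curve over a number field $k$, whose Jacobian $E$ satisfies \textup{\textbf{H}}. Assume that $\Sha(E/k')$ is finite for every solvable extension $k'/k$. Then $C$ has a point over a solvable extension of $k$.
\end{ithm}

We are unable to remove either assumption. When \textbf{H} fails, $E$ has root number $+1$ over every extension of even degree~\cite{dd09}, and our method produces no points. The unconditional result behind Theorem~(\textbf{B}) is Theorem~\ref{thm:divisible} below.

The proofs have three steps. Let $p$ be a prime, let $s$ be a nonzero class in the $p$-Selmer group of $E/k$, and let $K/k$ be a suitable quadratic extension. In Section~\ref{sec:modified} we replace the classical local conditions at finitely many primes by conditions attached to lines in $H^1(k_q,\FF_p)$. We choose these so that the modified Selmer group over $K$ is the line spanned by $s$.

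In Section~\ref{sec:twists} we show that this is the residual Selmer group of the twist of $E$ by a character $\chi$ of order $p$, which cuts out a field $F$ dihedral over $k$. For reasons of parity, $s$ then lifts to a $p$-adic Selmer class $x$. If $x$ comes from a point, then the torsor attached to $s$ has a point over $F$.

The last step, completed in Section~\ref{sec:applications}, is to find that point. Over number fields this is where we use the finiteness of $\Sha$. Over function fields we first arrange that a few places of multiplicative reduction give the height of $x$ a denominator which the other places cannot cancel. This forces $L(E/K,\chi,z)$ to have a \emph{simple} zero at $z=1$, and the Gross--Zagier formula of C.~Qiu~\cite{qiu} supplies the point.

The idea of splitting a torsor by means of points over dihedral extensions is taken from~\cite{cw}. Cutting a Selmer group down to one given class and then appealing to parity is the method of Swinnerton-Dyer~\cite{sd}; see also~\cite{hs}. The comparison of the Selmer groups of $E$ and of its twists inside one cohomology group, and the parity argument for dihedral twists, are due to Mazur and Rubin~\cite{mr07}. Our way of choosing auxiliary primes follows~\cite{kmr,mr18}. The cohomological description of the height over function fields is that of Schneider~\cite{schneider}.

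\section{Modified Selmer structures for $E[p]$}
\label{sec:modified}

In this section and the next, $k$ is a global field, $E/k$ is an elliptic curve, and $p\neq\operatorname{char}k$ is a prime. We put $M=E[p]$ and assume:
\begin{itemize}
\item[\textbf{NS}] The image of $G_k$ in $\Aut(M)$ is not solvable.
\end{itemize}
In particular $p\geq5$. Hypothesis \textbf{NS} is preserved by solvable extensions of $k$.

Fix a separable quadratic extension $K/k$ with nontrivial automorphism $\tau$. Let $S$ be the set of places of $k$ which are archimedean, divide $p$, or are bad for $E$. Put $E^+=E$, let $E^-$ be the twist of $E$ by $K/k$, and put $M^\pm=E^\pm[p]$. Since $p$ is odd,
$$H^1(K,M)=H^1(k,M^+)\oplus H^1(k,M^-).$$
The same decomposition holds semilocally, and is compatible with the Kummer maps.

\subsection{The Galois image}

\begin{lemma}
\label{lem:image}
Let $N/k$ be a solvable extension containing $\mu_p$. The image $\Delta$ of $G_N$ in $\Aut(M)$ does not depend on $N$. It contains $-1$ and acts absolutely irreducibly.
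\end{lemma}

\begin{proof}
The image of $G_{k(\mu_p)}$ is a nonsolvable subgroup of $\SL_2(\FF_p)$. By Dickson's classification it is isomorphic to $\SL_2(\FF_p)$ or to $\SL_2(\FF_5)$. It is therefore perfect, so it does not shrink in a solvable extension. It contains $-1$, the only involution of $\SL_2(\FF_p)$. Being nonsolvable, it cannot be triangularized over $\overline{\FF}_p$.
\end{proof}

Let $\PP$ be the set of primes $q\notin S$ of $k$ which split completely in $K(M)$. Note that $\mu_p\subset k_q$ for $q\in\PP$.

\begin{lemma}
\label{lem:chebotarev}
Let $X\subset H^1(K,M)$ be a finite subgroup and let $f\in\Hom(X,M)$. There are infinitely many $q\in\PP$ at which $X$ is unramified and for which some Frobenius element $\sigma$ above $q$ satisfies $c(\sigma)=f(c)$ for all $c\in X$.
\end{lemma}

\begin{proof}
Since $-1\in\Gal(K(M)/K)$, we have $H^1(K(M)/K,M)=0$. Hence $X$ injects into $\Hom(G_{K(M)},M)$. The image of the evaluation map $G_{K(M)}\to\Hom(X,M)$ is a $G_K$-submodule. As $M$ is absolutely irreducible, the elements of a proper submodule all vanish on some nonzero $c\in X$. So the evaluation map is surjective, and the lemma follows from Chebotarev's theorem.
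\end{proof}

\subsection{Local conditions attached to lines}

For $q\in\PP$ put $H_q=H^1(k_q,\FF_p)$. This is a plane over $\FF_p$, on which the cup product is a perfect alternating pairing. One of its $p+1$ lines is unramified, and we call the others \emph{ramified}. We have
$$H^1(k_q,M^\pm)\cong H_q\otimes M,$$
canonically up to an automorphism of $M$. The local Tate pairing is the tensor product of the cup product and the Weil pairing, so it is symmetric.

\begin{lemma}
\label{lem:planes}
The isotropic planes in $H_q\otimes M$ are the planes $\LL\otimes M$, with $\LL\subset H_q$ a line, and the planes $H_q\otimes m$, with $0\neq m\in M$.
\end{lemma}

\begin{proof}
View $H_q\otimes M$ as a space of $2\times2$ matrices. The quadratic form is a nonzero multiple of the determinant. A plane of singular matrices has either a common kernel or a common image.
\end{proof}

\begin{define}
A \emph{system of lines} $\LL=(\LL_q)_{q\in\Sigma}$ consists of a finite set $\Sigma\subset\PP$ and a ramified line $\LL_q\subset H_q$ for each $q\in\Sigma$. We define $\Sel^\pm(\LL)\subset H^1(k,M^\pm)$ by the following local conditions:
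\begin{itemize}
\item the Kummer image of $E^\pm(k_v)/p$, if $v\notin\Sigma$;
\item the plane $\LL_q\otimes M$, if $q\in\Sigma$.
\end{itemize}
\end{define}

Each of these local conditions is its own orthogonal complement.

\begin{prop}
\label{prop:line}
Suppose that $\Sel_p(E/k)$ and $\Sel_p(E/K)$ both have odd dimension, and let $0\neq s\in\Sel_p(E/k)$. There is a system of lines $\LL$ such that
$$\Sel^+(\LL)=\FF_p\,s\qquad\text{and}\qquad\Sel^-(\LL)=0.$$
\end{prop}

\begin{proof}
Consider the systems $\LL$ such that $s\in\Sel^+(\LL)$, the dimension $d^+$ of $\Sel^+(\LL)$ is odd, and the dimension $d^-$ of $\Sel^-(\LL)$ is even. The empty system is one of them. We show that $d^++d^-$ can be lowered unless $(d^+,d^-)=(1,0)$.

Apply Lemma~\ref{lem:chebotarev} to $X=\Sel^+(\LL)\oplus\Sel^-(\LL)$. We find $q\in\PP\setminus\Sigma$ such that the localization maps
$$\loc_q:\Sel^\pm(\LL)\longrightarrow H^1_{\rm ur}(k_q,M^\pm)\cong M$$
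satisfy $\loc_q(s)=0$ and are surjective for each sign with $d^\pm\geq2$. For a sign with $d^\pm\leq1$ the map is then zero.

Let $R^\pm\subset H_q\otimes M$ be the image of the Selmer group obtained from $\Sel^\pm(\LL)$ by dropping the condition at $q$. By Poitou--Tate duality \cite[I.4.10]{milne}, $R^\pm$ is its own orthogonal complement, so it is an isotropic plane. Its intersection with the unramified plane is $\loc_q\Sel^\pm(\LL)$, which has dimension $0$ or $2$. Lemma~\ref{lem:planes} shows that $R^\pm=\Lambda^\pm\otimes M$ for some lines $\Lambda^\pm\subset H_q$.

Choose a ramified line $\LL_q$ different from $\Lambda^+$ and $\Lambda^-$, and adjoin it to $\LL$. Since $R^\pm\cap(\LL_q\otimes M)=0$, the new Selmer groups are the kernels of $\loc_q$ on the old ones. The class $s$ survives, each dimension which was at least $2$ drops by $2$, and a dimension which was at most $1$ is unchanged.
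\end{proof}

\section{Dihedral twists of $E$}
\label{sec:twists}

Throughout this section we assume that $\Sel_p(E/k)$ and $\Sel_p(E/K)$ have odd dimension. Since $E(K)[p]=0$ and the Cassels--Tate pairing is alternating, it is the same to assume that the two $p^\infty$-Selmer groups have odd corank. We fix $s$ and $\LL=(\LL_q)_{q\in\Sigma}$ as in Proposition~\ref{prop:line}.

\subsection{Choosing the character $\chi$}

\begin{prop}
\label{prop:character}
There are a prime $q_0\notin S\cup\Sigma$ of $k$ and a character $\chi:G_K\to\FF_p$ with the following properties.
\begin{itemize}
\item[(i)] The prime $q_0$ splits in $K$, and its Frobenius acts on $M$ as $-1$.
\item[(ii)] We have $\chi^\tau=-\chi$, and $\chi$ is ramified exactly at the primes above $\Sigma\cup\{q_0\}$.
\item[(iii)] The restriction $\chi_v$ is zero if $v$ lies above $S$, and spans $\LL_q$ if $v$ lies above $q\in\Sigma$.
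\end{itemize}
\end{prop}

\begin{proof}
Let $Z$ be the set of places of $K$ above $S\cup\Sigma$. For each $q\in\Sigma$, choose one of the two primes $\qq\mid q$ and a generator $\psi_\qq$ of $\LL_q$. Put $\psi_v=0$ for the other $v\in Z$. We regard $\psi_v$ as a character of $K_v^\times$. Consider the finite group
$$Y=\{\alpha\in K^\times/K^{\times p}:\ p\mid\ord_v(\alpha)\text{ for all }v\notin Z\}.$$
Fix a primitive $p$-th root of unity $\omega\in k^{\rm sep}$. By Kummer theory there is $\sigma\in G_{K(\mu_p)}$ such that
$$\sigma(\alpha^{1/p})/\alpha^{1/p}=\omega^{\sum_{v\in Z}\psi_v(\alpha)}\qquad\text{for all }\alpha\in Y.$$
Lemma~\ref{lem:image}, applied to $K(\mu_p)$ and $K(\mu_p,Y^{1/p})$, allows us to assume that $\sigma$ acts on $M$ as $-1$.

Choose $q_0\notin S\cup\Sigma$ with Frobenius $\sigma$ in the Galois extension $K(M,Y^{1/p})$ of $k$, and let $\rr\mid q_0$ be the corresponding prime of $K$. Then (i) holds. The $p$-th power residue symbol gives a surjection $\theta:\OO_\rr^\times\to\FF_p$ such that $\theta(\alpha)=\sum_{v\in Z}\psi_v(\alpha)$ for $\alpha\in Y$.

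Let $J$ be the id\`ele group of $K$, and let $J_0=\prod_{v\in Z}K_v^\times\times\prod_{v\notin Z}\OO_v^\times$. The character $\sum_{v\in Z}\psi_v-\theta$ of $J_0$ vanishes on $J_0\cap K^\times J^p$. It therefore extends to a character $\psi$ of $J/K^\times J^p$, which is continuous because $J_0$ is open. By class field theory, $\psi$ is a character of $G_K$. It has the restrictions $\psi_v$ for $v\in Z$, and outside $Z$ it is ramified exactly at $\rr$. Take $\chi=\psi-\psi^\tau$.
\end{proof}

Fix such a $\chi$, and let $F/K$ be the cyclic extension of degree $p$ which it cuts out. Then $F/k$ is Galois, with dihedral group of order $2p$.

\subsection{The Selmer group of the twist}

Put $\OO=\ZZ_p[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. Let $\Phi$ be its field of fractions and let $\pi=\zeta-1$. Put $T=T_pE$ and $V=T\otimes\QQ_p$. Let $T_\chi$ be $T\otimes\OO$, with $g\in G_K$ acting as $g\otimes\zeta^{\chi(g)}$, and put
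$$V_\chi=T_\chi\otimes\QQ_p,\qquad W_\chi=V_\chi/T_\chi.$$
We identify $M=T_\chi/\pi T_\chi$ with $W_\chi[\pi]$ through multiplication by $\pi^{-1}$. The Weil pairing induces a perfect $\OO$-bilinear pairing $T_\chi\times T_{-\chi}\to\OO(1)$.

We use the local conditions $H^1_f$ of Bloch and Kato~\cite[\S3]{bk}. If $v\nmid p$ is finite, then $H^i(K_v,V_\chi)=0$ for all $i$. This follows from the finiteness of the $p$-power torsion of $E$ over local fields, local duality and the Euler characteristic formula. If $v\mid p$, then $\chi_v=0$ and $H^1_f(K_v,V_\chi)$ is spanned by the Kummer classes of local points. We define $H^1_f(K_v,T_\chi)$ and $H^1_f(K_v,W_\chi)$ to be the inverse image and the image of $H^1_f(K_v,V_\chi)$. We write $H^1_f(K,\cdot)$ for the resulting Selmer groups.

\begin{prop}
\label{prop:residual}
$H^1_f(K,W_\chi)[\pi]=\FF_p\,s$.
\end{prop}

\begin{proof}
As $M^{G_K}=0$, we have $H^1(K,M)=H^1(K,W_\chi)[\pi]$. The inverse image of $H^1_f(K_v,W_\chi)$ in $H^1(K_v,M)$ is the reduction of $H^1_f(K_v,T_\chi)$ modulo $\pi$. We compute this reduction at each place.

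If $v$ lies above $S$, then $\chi_v=0$. Hence $H^1_f(K_v,T_\chi)=H^1_f(K_v,T)\otimes\OO$, and the reduction is the Kummer image of $E(K_v)/p$. If $v$ does not lie above $S\cup\Sigma\cup\{q_0\}$, then $T_\chi$ is unramified. The reduction is $H^1_{\rm ur}(K_v,M)$, which is again the Kummer image. If $v\mid q_0$, then $M^{G_{K_v}}=0$, so $H^1(K_v,M)=0$.

Finally let $v$ lie above $q\in\Sigma$. Some element of inertia acts on $W_\chi$ as $\zeta$, so $H^0(K_v,W_\chi)=W_\chi[\pi]=M$. The connecting map identifies this group with $H^1(K_v,T_\chi)=H^1_f(K_v,T_\chi)$. If $t\in T$ lifts $m\in M$, the corresponding cocycle is
$$g\longmapsto\pi^{-1}\bigl(\zeta^{\chi(g)}gt-t\bigr).$$
Since $gt\equiv t\pmod p$ and $\pi^2\mid p$, it reduces to $g\mapsto\chi(g)m$. The local condition is therefore $\LL_q\otimes M$.

It follows that $H^1_f(K,W_\chi)[\pi]=\Sel^+(\LL)\oplus\Sel^-(\LL)=\FF_p\,s$.
\end{proof}

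Thus $H^1_f(K,W_\chi)$ is either a nonzero finite cyclic $\OO$-module or is isomorphic to $\Phi/\OO$. The same holds with $-\chi$ in place of $\chi$. Let $\xi\in\Sha(E/k)$ be the image of $s$, and let $\xi_F$ be its restriction to $F$.

\begin{cor}
\label{cor:lift}
Suppose that $H^1_f(K,V_\chi)\neq0$. Then:
\begin{itemize}
\item[(i)] $H^1_f(K,T_\chi)$ is free of rank one over $\OO$, and has a generator $x$ which reduces to $s$;
\item[(ii)] $\xi_F$ lies in the maximal divisible subgroup of $\Sha(E/F)[p^\infty]$;
\item[(iii)] if $\rank E(F)>\rank E(K)$, then $\xi_F=0$.
\end{itemize}
\end{cor}

\begin{proof}
We have $H^1_f(K,W_\chi)\cong\Phi/\OO$. The module $H^1_f(K,T_\chi)$ is torsion free, and its tensor product with $\Phi/\OO$ is the divisible part of $H^1_f(K,W_\chi)$. This proves (i).

Since $p/\pi\notin p\OO$, there is a $\ZZ_p$-linear map $\beta:\OO\to\ZZ_p$ with $\beta(p/\pi)=1$. It induces $G_F$-equivariant maps $V_\chi\to V$ and $W_\chi\to E[p^\infty]$, the second of which is the identity on $M$. Hence the class
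$$y=\beta(\res_F\pi^{-1}x)\in H^1_f(F,V)$$
has the same image in $H^1(F,E[p^\infty])$ as $s$. The image of $H^1_f(F,V)$ is a divisible subgroup of $\Sel_{p^\infty}(E/F)$, which proves (ii).

If the rank grows, then every nontrivial character of $\Gal(F/K)$ occurs in $E(F)\otimes\Phi$. So $E(F)\otimes\Phi\subset H^1_f(F,V_\chi)$ meets the line
$$H^1_f(F,V_\chi)^{\Gal(F/K)}=\Phi\cdot\res_Fx$$
nontrivially. It follows that $y\in E(F)\otimes\QQ_p$, and hence $\xi_F=0$.
\end{proof}

\subsection{Number fields}

\begin{thm}
\label{thm:divisible}
Let $k$ be a number field, and suppose that $E/k$ and $p$ satisfy \textup{\textbf{NS}}. Suppose that the $p^\infty$-Selmer groups of $E$ over $k$ and over a quadratic extension $K$ have odd corank. For every $\xi\in\Sha(E/k)[p]$ there is an extension $F_0/k$ of degree $p$, with dihedral Galois closure, such that:
\begin{itemize}
\item[(i)] $\xi_{F_0}$ lies in the maximal divisible subgroup of $\Sha(E/F_0)[p^\infty]$;
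\item[(ii)] above each $v\in S$ there is a place of $F_0$ with completion $k_v$.
\end{itemize}
\end{thm}

\begin{proof}
Let $s$ be a lift of $\xi$ to the Selmer group if $\xi\neq0$, and any nonzero Selmer class otherwise. Construct $\chi$ and $F$ as above.

Since $\chi^\tau=-\chi$, the lattice $\Ind_K^k\OO(\chi)$ has a perfect symmetric $\OO$-bilinear form invariant under $G_k$, for which the two $G_K$-eigenlines are isotropic. Tensor this form with the Weil pairing, and compose it with an $\OO$-generator of $\Hom(\OO,\ZZ_p)$. We obtain a perfect alternating pairing on $\Ind_K^kT_\chi$ with values in $\ZZ_p(1)$, for which all elements of $\OO$ are self-adjoint.

We apply the theorems of Flach~\cite[Theorems 1 and 2]{flach}. They attach functorially to such a pairing a perfect skew-symmetric pairing $\langle\ ,\ \rangle$ on the Bloch--Kato Selmer group modulo its maximal divisible subgroup. By Shapiro's lemma the Selmer group in question is $H^1_f(K,W_\chi)$. If it were finite, it would be generated over $\OO$ by one element $y\neq0$. For all $a\in\OO$ we would have
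$$\langle ay,y\rangle=\langle y,ay\rangle=-\langle ay,y\rangle,$$
so the pairing would vanish. This contradiction shows that $H^1_f(K,V_\chi)\neq0$.

Let $F_0\subset F$ be a subfield of degree $p$ over $k$. Assertion (i) follows from Corollary~\ref{cor:lift}(ii) by corestriction, since $[F:F_0]=2$. A decomposition group at $v\in S$ in $\Gal(F/k)$ has order at most $2$, so one of its conjugates lies in $\Gal(F/F_0)$. This gives (ii).
\end{proof}

\subsection{Function fields}
\label{subsec:function}

In this subsection $k$ is a function field. We assume that $E$ has split multiplicative reduction at every bad place, that one bad place $\infty$ is inert in $K$, and that all the others split in $K$.

Let $U$ be the affine curve obtained from the smooth projective model of $K$ by removing the bad places and the places at which $\chi$ ramifies. Fix a nonzero character $\gamma:G_K\to\ZZ_p$ which factors through the Galois group $\Gamma$ of the maximal constant extension. Let $L(E/K,\chi,z)$ be the $L$-function of $E/K$ twisted by $\zeta^\chi$, with centre $z=1$. Its order of vanishing at the centre does not depend on the complex embedding of $\QQ(\zeta)$.

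\begin{prop}
\label{prop:Lfunction}
The spaces $H^1_f(K,V_{\chi})$ and $H^1_f(K,V_{-\chi})$ are nonzero. If the class $x$ of Corollary~\ref{cor:lift} satisfies $x\cup\gamma\neq0$ in $H^2(U,V_\chi)$, then $L(E/K,\chi,z)$ has a simple zero at $z=1$.
\end{prop}

\begin{proof}
Let $\overline U$ be the base change of $U$ to the algebraic closure of its field of constants, and put $H=H^1(\overline U,V_\chi)$. The other groups $H^i(\overline U,V_\chi)$ vanish, by Lemma~\ref{lem:image} and because $U$ is affine. Thus
$$H^1_f(K,V_\chi)=H^1(U,V_\chi)=H^\Gamma,\qquad H^2(U,V_\chi)=H_\Gamma,$$
and cup product with $\gamma$ is a nonzero multiple of the natural map $H^\Gamma\to H_\Gamma$.

Conjugation by $\tau$ shows that $L(E/K,\chi,z)=L(E/K,-\chi,z)$. The Euler factors outside $U$ have neither a zero nor a pole at $z=1$. The space $H$ is dual to $H^1_c(\overline U,V_{-\chi})$. By Grothendieck's trace formula, the order of vanishing at $z=1$ is therefore the dimension of the generalized $1$-eigenspace of Frobenius on $H$.

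We compute the sign of the functional equation. At a place of $k$ which splits in $K$, the two local root numbers have product $1$. At a place which does not split, the decomposition group in $\Gal(F/k)$ has even order and the inertia group has order at most $2$. The decomposition group then has order $2$, so $\chi_v=0$. The local root number at such a place is $1$ if the reduction is good, and is $-1$ at $\infty$. So the sign is $-1$, and $H^\Gamma\neq0$. The same argument applies to $-\chi$.

By Corollary~\ref{cor:lift}, $H^\Gamma$ is the line spanned by $x$. If $x$ has nonzero image in $H_\Gamma$, this line is the whole generalized eigenspace.
\end{proof}

Let $x'\in H^1_f(K,T_{-\chi})$ be a class which reduces to $s$, as provided by Corollary~\ref{cor:lift} for $-\chi$. For every place $v$, the connecting map
$$\delta:H^0(K_v,W_{-\chi})\longrightarrow H^1(K_v,T_{-\chi})$$
is an isomorphism. Write $\loc_v(x')=\delta(b_v)$, and define
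$$\lambda_v=\inv_v\bigl(\loc_v(x)\cup\gamma\cup b_v\bigr)\in\Phi/\OO.$$
Note that $\lambda_v$ is killed by the exponent of $H^0(K_v,W_{-\chi})$.

\begin{lemma}
\label{lem:reciprocity}
If $\sum_{v\notin U}\lambda_v\neq0$, then $x\cup\gamma\neq0$ in $H^2(U,V_\chi)$.
\end{lemma}

\begin{proof}
Otherwise $x\cup\gamma=\delta(y)$ in $H^2(U,T_\chi)$ for some $y\in H^1(U,W_\chi)$. The reciprocity law for the Brauer group, applied to $y\cup x'\in H^2(U,(\Phi/\OO)(1))$, gives $\sum_{v\notin U}\inv_v(y\cup x')=0$. But
$$\inv_v(y\cup\delta b_v)=\pm\inv_v(\delta y\cup b_v)=\pm\lambda_v,$$
with a sign which does not depend on $v$.
\end{proof}

Let $v$ be a bad place of $K$. Write $E(K_v)=K_v^\times/t_v^{\ZZ}$, and put $n_v=\ord_v(t_v)$. Since $\chi_v=0$, the Kummer map identifies $H^1(K_v,T_{\pm\chi})$ with $E(K_v)^\wedge\otimes\OO$, where ${}^\wedge$ denotes $p$-adic completion. The valuation induces maps
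$$\ord_v:H^1(K_v,T_{\pm\chi})\longrightarrow\OO/n_v\OO.$$

\begin{lemma}
\label{lem:tate}
Let $d_v$ be the value of $\gamma$ at a Frobenius element at the bad place $v$. Up to a universal sign,
$$\lambda_v=\frac{d_v}{n_v}\,\ord_v(x)\,\ord_v(x')\qquad\text{in }\Phi/\OO.$$
\end{lemma}

\begin{proof}
Both sides are $\OO$-bilinear in the two local classes. We may therefore replace these by the Kummer classes of two points of $E(K_v)[p^\infty]=E(K_v)^\wedge$, represented by $u,u'\in K_v^\times$. Up to sign, $b_v$ is then the point $u'$.

Consider the exact sequence $0\to\ZZ_p(1)\to T\to\ZZ_p\to0$ of the Tate curve. The class of $u$ comes from $H^1(K_v,\ZZ_p(1))$. Since $\gamma$ is unramified, $u\cup\gamma\in H^2(K_v,\ZZ_p(1))$ has invariant $\pm d_v\ord_v(u)$. The submodule $\ZZ_p(1)$ pairs with $u'$ through the image of $u'$ in $E[p^\infty]/\mu_{p^\infty}=\QQ_p/\ZZ_p$. That image is $\ord_v(u')/n_v$.
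\end{proof}

We shall use the following case of the Gross--Zagier formula over function fields, which is valid in every characteristic.

\begin{thm}[Qiu~\cite{qiu}]
\label{thm:gz}
Let $E/k$, $K$ and $\infty$ be as in this subsection. Let $\chi$ be a character of $G_K$ of odd prime order, with $\chi^\tau=-\chi$ and $\chi_\infty=0$, and let $F$ be the field which it cuts out. If $L(E/K,\chi,z)$ has a simple zero at $z=1$, then $\rank E(F)>\rank E(K)$.
\end{thm}

This is the main formula of~\cite{qiu} for the incoherent quaternion algebra ramified only at $\infty$, whose modular curves are the Drinfeld curves parametrizing $E$. The formula expresses the height of the $\chi$-component of a CM point as a nonzero multiple of $L'(E/K,\chi,1)$ times a product of local toric periods. By the theorem of Tunnell and Saito these periods are nonzero on suitable vectors. Indeed, every place other than $\infty$ is split in $K$ or good for $E$, and at $\infty$ both the quaternionic representation and the character are trivial.

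\begin{cor}
\label{cor:function}
If $\sum_{v\notin U}\lambda_v\neq0$, then $\xi_F=0$.
\end{cor}

\begin{proof}
Combine Lemma~\ref{lem:reciprocity}, Proposition~\ref{prop:Lfunction}, Theorem~\ref{thm:gz} and Corollary~\ref{cor:lift}(iii).
\end{proof}

\section{Applications to solvable points}
\label{sec:applications}

\subsection{Reductions}

The following lemma is standard.

\begin{lemma}
\label{lem:local}
Let $Z$ be a finite set of places of a global field $k$, and let $L_v/k_v$ be a finite Galois extension for each $v\in Z$. There is a solvable Galois extension of $k$ whose completions above each $v\in Z$ are isomorphic to $L_v$.
\end{lemma}

\begin{proof}
Local Galois groups are solvable, so each nontrivial $L_v/k_v$ has a cyclic subextension $L'_v$ of prime degree. Put $L'_v=k_v$ at the other places of $Z$. By the Grunwald--Wang theorem in prime degree, some abelian extension of $k$ has the completions $L'_v$. Continue over that field by induction on $\max_v[L_v:k_v]$. Finally take the Galois closure, which does not change the completions.
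\end{proof}

Let $\xi\in H^1(k,E)$ be the class of $C$. It suffices to split each primary component of $\xi$, so assume that $\xi$ has order $p^n$.

Suppose first that $p\neq\operatorname{char}k$ and that \textbf{NS} fails. Then $k(E[p^n])/k$ is solvable. A lift of $\xi$ to $H^1(k,E[p^n])$ becomes a homomorphism over that field, so it is killed by a further abelian extension.

Suppose next that $p=\operatorname{char}k$. The same argument applies over the perfect closure of $k$, with the cyclic Galois module $E(\overline k)[p^n]$ in place of $E[p^n]$. It shows that $\xi$ is killed by a finite purely inseparable extension of a solvable extension.

\emph{From now on we assume that $p\neq\operatorname{char}k$ and that \textup{\textbf{NS}} holds.}

\subsection{Proof of Theorem (A)}

By induction on $n$, it is enough to split a class $\xi$ of order $p$. Lift it to $s_0\in H^1(k,M)$. The invariant $j(E)$ is not constant, since otherwise $E$ would become constant over a solvable extension and \textbf{NS} would fail. We construct a solvable tower
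$$k\subset k_1\subset k_2\subset k_3\subset K$$
and apply \S\ref{subsec:function} to $K/k_3$.

\smallskip
\emph{The field $k_1$.} By Lemma~\ref{lem:local} there is a solvable extension $k_1/k$ over which $s_0$ is everywhere unramified and is locally trivial at the bad places, and over which all bad reduction is split multiplicative. In particular $s_0\in\Sel_p(E/k_1)$. There is a bad place, because $j(E)$ has a pole. After a quadratic extension in which this place splits, we may assume that there are at least two.

Fix a bad place $w$ of $k_1$. Fix also a surjective character $\gamma:G_{k_1}\to\ZZ_p$ cutting out the constant $\ZZ_p$-extension, and let $d\neq0$ be its value at a Frobenius element at $w$. For each bad place $v\neq w$, let $L_v$ be the unramified extension of $k_{1,v}$ of degree $4(p-1)$. Choose $b\geq1$ such that $p^b$ kills all the groups $E(L_v)[p^\infty]$. Then choose an integer
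\begin{equation}
\label{eqn:a}
a>b+\ord_p(d).
\end{equation}

\smallskip
\emph{The field $k_2$.} We perform the following operation $a$ times, starting from $k_1$. Using weak approximation, adjoin a $p$-th root of an element which is a uniformizer at the place above $w$ and a $p$-th power at all the other bad places. Let $k_2$ be the resulting solvable extension.

The place $w$ is totally ramified in $k_2$, and we keep the name $w$ for the place above it. The valuation $m$ of the Tate parameter at $w$ is now divisible by $p^a$. Every completion of $k_2$ above a bad place $v\neq w$ of $k_1$ is contained in $k_{1,v}(\mu_p)$.

\smallskip
\emph{The field $k_3$.} Choose a bad place $\infty\neq w$ of $k_2$. For each bad place $v$ of $k_2$, choose a local point $P_v\notin E[2]$ as follows.
\begin{itemize}
\item $P_w\in E(k_{2,w})$ is the image of a uniformizer under the Tate parametrization.
\item $P_\infty$ is defined over the unramified quadratic extension of $k_{2,\infty}$, and its conjugate is $-P_\infty$.
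\item At the other bad places, $P_v\in E(k_{2,v})$ is arbitrary.
\end{itemize}
The double cover $E\to E/{\pm1}=\mathbb{P}^1$ is \'etale at these points. Choose a point of $\mathbb{P}^1(k_2)$ close to all their images, let $P$ be a point of $E$ above it, and put $k_3=k_2(P)$.

If the approximation is close enough, then $k_3/k_2$ is a separable quadratic extension in which $\infty$ is inert and all the other bad places split. Moreover $P\equiv\pm P_w$ modulo $pE(k_{2,w})$ at each of the two places above $w$. Let
$$s\in\Sel_p(E/k_3)$$
be the sum of $s_0$ and the Kummer class of $P$. Its image in $H^1(k_3,E)$ is the restriction of $\xi$. Its localizations above $w$ are the Kummer classes of $\pm P_w$. These are nonzero since $p\mid m$, so $s\neq0$.

\smallskip
\emph{The field $K$.} Let $K/k_3$ be a separable quadratic extension in which the place above $\infty$ is inert and all the other bad places split. Both $k_3$ and $K$ have an odd number of bad places, so $E$ has root number $-1$ over both. By the theorem of Trihan and Yasuda~\cite{ty}, the corank of the $p^\infty$-Selmer group over a global function field has the same parity as the analytic rank. Hence both coranks are odd, and all the assumptions of \S\ref{subsec:function} hold for $K/k_3$, the class $s$ and the restriction of $\gamma$.

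\smallskip
Let $\chi$, $F$, $U$, $x$ and $x'$ be as in that subsection. We compute $p^b\sum_{v\notin U}\lambda_v$.

If $\chi$ ramifies at $v$, then $H^0(K_v,W_{-\chi})$ is killed by $\pi$. If $v$ is bad and does not lie above $w$, then $\chi_v=0$, and $K_v$ embeds in one of the fields $L_{v'}$ used to define $b$. In both cases $p^b\lambda_v=0$.

There remain the four places $v$ of $K$ above $w$. Each has completion $k_{2,w}$, so $d_v=d$ and $n_v=m$. Both $x$ and $x'$ reduce to $s$, and therefore
$$\ord_v(x)\equiv\ord_v(x')\equiv\pm1\pmod\pi.$$
By Lemma~\ref{lem:tate}, these four places contribute $\pm du/m$ for some $u\in\OO$ with $u\equiv4\pmod\pi$. Since $u$ is a unit and $p^a\mid m$, inequality~\eqref{eqn:a} gives
$$p^b\sum_{v\notin U}\lambda_v=\pm\frac{p^bdu}{m}\neq0\qquad\text{in }\Phi/\OO.$$
Corollary~\ref{cor:function} shows that $\xi$ is killed by $F$, which is solvable over $k$. This proves Theorem~(\textbf{A}).\qed

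\subsection{Proof of Theorem (B)}

We use two theorems of T.~and V.~Dokchitser on an elliptic curve $E$ over a number field $k$. We denote root numbers by $\varepsilon$.
\begin{itemize}
\item[\textbf{D1}] Hypothesis \textbf{H} holds if and only if $\varepsilon(E/K)=-1$ for some quadratic extension $K/k$ \cite[Theorem 1]{dd09}.
\item[\textbf{D2}] If $\Sha(E/k(E[2]))$ has finite $2$- and $3$-primary parts, then $(-1)^{\rank E(k)}=\varepsilon(E/k)$ \cite[Theorem 1.2]{dd11}.
\end{itemize}

\begin{lemma}
\label{lem:sha}
There is a solvable extension of $k$ over which \textup{\textbf{H}} still holds and $\xi$ is everywhere locally trivial.
\end{lemma}

\begin{proof}
Let $v$ be a place at which \textbf{H} is verified. We first find a finite extension $L/k_v$ which splits $\xi$ and over which the local condition in \textbf{H} persists. If $v$ is real we take $L=k_v$, as $p$ is odd.

Suppose that $v$ is finite. The index of a genus one curve divides the square of its period~\cite{lt}, and by Riemann--Roch it is the degree of a closed point. So $\xi$ is split by some $L/k_v$ of $p$-power degree. Let $G\supset G'$ be the images of $G_{k_v}$ and $G_L$ in $\Aut(T_rE)$. We must show that $G'$ is not abelian.

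If the reduction is potentially multiplicative, no open subgroup of $G$ is abelian. Otherwise the inertia subgroup $I\subset G$ is cyclic of order dividing $4$ or $6$, or is one of $\ZZ/3\rtimes\ZZ/4$, $Q_8$ and $\SL_2(\FF_3)$ \cite[\S5.6]{serre}. The orders of $I$ and $\Aut(I)$ have no prime factor other than $2$ and $3$. Since $G/I$ is procyclic, the same is true of the index of the centre $Z(G)$. As $[G:G']$ is a power of $p\geq5$, we get $G=G'Z(G)$. Hence $G'$ is not abelian.

By Lemma~\ref{lem:local} there is a solvable Galois extension of $k$ having a completion which contains $L$. The fixed field of the corresponding subgroup of the decomposition group has a place $v'$ with completion $L$. Over this field, apply Lemma~\ref{lem:local} once more. Take the trivial extension at $v'$, and take splitting fields of $\xi$ at the finitely many places where $\xi$ is not locally trivial.
\end{proof}

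Call a place $v$ \emph{odd} if there is a quadratic field extension $L/k_v$ with $\varepsilon(E/L)=-1$. An odd place is real or bad. In a quadratic extension the split places contribute $1$ to the root number, so \textbf{D1} shows that \textbf{H} implies the existence of an odd place. By Lemma~\ref{lem:sha}, the next proposition therefore completes the proof of Theorem~(\textbf{B}).

\begin{prop}
Suppose that $k$ has an odd place, and that $\Sha(E/k')$ is finite for every solvable extension $k'/k$. Then every $\xi\in\Sha(E/k)[p^\infty]$ is killed by a solvable extension.
\end{prop}

\begin{proof}
We use induction on the order $p^n>1$ of $\xi$, allowing $k$ to vary. After a quadratic extension in which an odd place splits, we may assume that there are two odd places $v$ and $v'$.

Choose a quadratic extension $k_1/k$ whose completion at $v$ is a field with local root number $-1$, and in which all the other archimedean or bad places split. Then $\varepsilon(E/k_1)=-1$, and $k_1$ has an odd place above $v'$. Using this place in the same way, we find a quadratic extension $K/k_1$ with $\varepsilon(E/K)=-1$. By \textbf{D2} and the finiteness assumption, the $p^\infty$-Selmer groups of $E$ over $k_1$ and $K$ have odd corank.

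Apply Theorem~\ref{thm:divisible} to the restriction of $p^{n-1}\xi$ to $k_1$. Since $\Sha(E/F_0)$ is finite, this class is killed by $F_0$. Thus $\xi_{F_0}\in\Sha(E/F_0)$ has order less than $p^n$. By Theorem~\ref{thm:divisible}(ii), the field $F_0$ has an odd place, and the induction hypothesis applies.
\end{proof}

We end with a statement about the maximal solvable extension $k^{\rm sol}$ itself.

\begin{cor}
Let $E$ be an elliptic curve over a number field $k$. Assume that $k$ has a real place or that $j(E)$ is not integral, and that $\Sha(E/k')$ is finite for every solvable extension $k'/k$. Then $H^1(k^{\rm sol},E)=0$.
\end{cor}

\begin{proof}
A $p$-primary class is defined over some finite solvable Galois extension $N/k$ containing $\sqrt{-1}$. If $j(E)$ is not integral, apply Theorem~(\textbf{B}) over $N$.

Otherwise let $N^+$ be the fixed field of a complex conjugation in $\Gal(N/k)$. Then $N^+$ has a real place and $N=N^+(\sqrt{-1})$. We may assume that $p$ is odd, since \textbf{NS} fails for $p=2$. The class is then the sum of the restrictions of a class for $E/N^+$ and a class for its quadratic twist by $-1$. The finiteness assumption passes to this twist, and Theorem~(\textbf{B}) applies to both classes.
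\end{proof}

\end{document}
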